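\documentclass{article}

\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\newcommand{\RE}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\width}{\mathrm{width}}
\newcommand{\inter}{\mathrm{int}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\KK}{\mathcal{K}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Optimal Convexity Testing in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convexity tester must distinguish, with few queries, a convex object from one that is $\eps$-far from convex. We determine the query complexity of this task in every constant dimension $d$ for (i) subsets of the unit cube, (ii) functions $[0,1]^d \to [0,1]$ under the $L_1$ distance, and (iii) real functions on the grid $[n]^d$ under the Hamming distance. For $d \geq 3$ in the first two cases, and $d \geq 2$ in the third, the number of adaptive queries drops\\
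(i) from $O(1/\eps^{(d+1)/2})$ to $O(1/\eps)$,\\
(ii) from $O(1/\eps^{d/2})$ to $O(1/\eps)$, and\\
(iii) from $O(n^{d-1})$, for constant $\eps$, to $O((\log n)/\eps)$.\\
Bounds (i) and (ii) are optimal and are achieved with one-sided error. Bound (iii) has two-sided error and is optimal for $n^{-0.99} \leq \eps \leq 1/9$.

Earlier testers for (i) and (ii) learn the entire object. Ours explore, on average, a few paths in a hierarchy of ellipsoids that approximate Macbeath regions. Such hierarchies were developed to approximate a known convex body. We show that they can be generated locally from an oracle, and that they certify convexity when it has not been promised.
\end{abstract}

\section{Introduction} \label{s:intro}

This paper gives testers of optimal query complexity for the convexity of sets and of functions in $d$-dimensional space. An \emph{$\eps$-tester} is a randomized algorithm with oracle access to its input. It must accept convex inputs, and reject inputs at distance at least $\eps$ from every convex one, in each case with probability at least $2/3$. It has \emph{one-sided error} if it never rejects a convex input. Our starting point is the hierarchy of Macbeath ellipsoids of Arya, da Fonseca, and Mount~\cite{AFM17a}, and their recursive use of it to construct $\eps$-kernels~\cite{AFM17b}.

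The dimension $d$ is a constant, and the factors hidden by the $O$-notation depend on it. We count queries and make no claim about running time. All our testers are adaptive. Sets and functions on continuous domains are assumed to be measurable.

Section~\ref{ss:cont} states the results for continuous domains, and Section~\ref{ss:disc} the result for grids. Section~\ref{ss:tech} outlines the proofs and the sources of their ideas.

\subsection{Continuous Results} \label{ss:cont}

\subparagraph{Sets.}
The input is a set $S \subseteq [0,1]^d$, and a query asks whether a point belongs to $S$. The distance between two sets is the volume of their symmetric difference. Raskhodnikova~\cite{Ras03} initiated the study of the planar case. There, Berman, Murzabulatov, and Raskhodnikova showed that the complexity is $\Theta(1/\eps)$ with adaptive queries~\cite{BMR19a} and $\Theta(1/\eps^{4/3})$ with uniform samples~\cite{BMR19b}.

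For $d \geq 3$, the exponent of $1/\eps$ grows linearly with $d$ in the published bounds. Rademacher and Vempala~\cite{RaV04} obtained $(cd/\eps)^d$ queries in a closely related model. The best bound we are aware of is $O(1/\eps^{(d+1)/2})$. It follows from learning the set from random samples~\cite{BaL88,Sch92} and the reduction of testing to learning~\cite{GGR98}. A separate line of work studies the dependence on $d$ for constant $\eps$~\cite{CFSS17,CDNSW25}, which we do not address. We show that the planar bound holds in all dimensions.

\begin{theorem} \label{thm:sets}
Convexity of a set $S \subseteq [0,1]^d$ can be $\eps$-tested with one-sided error using $O(1/\eps)$ membership queries. Every $\eps$-tester needs $\Omega(1/\eps)$ queries as $\eps \to 0$.
\end{theorem}

\subparagraph{Bounded Functions.}
Berman, Raskhodnikova, and Yaroslavtsev~\cite{BRY14} introduced testing of $[0,1]$-valued functions under $L_p$ distances. Their $L_1$-tester for convexity, stated for fine grids, learns the function and makes $O(1/\eps^{d/2} + 1/\eps)$ queries. This is optimal for $d \leq 2$. (See~\cite{FMMN25} for Lipschitz functions in high dimension.) We consider the continuous cube, where the distance is measured to the convex functions $[0,1]^d \to [0,1]$.

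\begin{theorem} \label{thm:lp}
Let $p \geq 1$ be a constant. Convexity of a function $f \colon [0,1]^d \to [0,1]$ can be $\eps$-tested in the $L_p$ distance with one-sided error using $O(1/\eps^p)$ queries. Every $\eps$-tester needs $\Omega(1/\eps^p)$ queries as $\eps \to 0$.
\end{theorem}

\subsection{Discrete Results} \label{ss:disc}

\subparagraph{Functions on a Grid.}
Let $[n] = \{1,\ldots,n\}$. A real function on a finite subset of $\RE^d$ is \emph{convex} if it extends to a convex function on $\RE^d$. The distance between two functions is now the fraction of points on which they differ, and the values are arbitrary reals.

Parnas, Ron, and Rubinfeld~\cite{PRR03} gave a tester on $[n]$ with $O((\log n)/\eps)$ queries and asked for the complexity in higher dimensions. Belovs, Blais, and Bommireddi~\cite{BBB20} proved that $\Omega(\log(\eps n)/\eps)$ queries are necessary on $[n]$, and that non-adaptive testers on $[n]^d$ need $\Omega((n/d)^{d/2})$ queries. For the stripe $[3] \times [n]$ they gave an adaptive tester with $O((\log^2 n)/\eps)$ queries. For $[n]^d$ and constant $\eps$, the best upper bound they report is $O(n^{d-1})$, due to Ben-Eliezer~\cite{Ben19}, and they ask whether polylogarithmically many queries suffice. We obtain the exact order of growth.

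\begin{theorem} \label{thm:grid}
Let $X = [n_1] \times \cdots \times [n_d]$ have $N \geq 2$ points. Convexity of a function $f \colon X \to \RE$ can be $\eps$-tested using $O((\log N)/\eps)$ queries. For $X = [n]^d$ and $n^{-0.99} \leq \eps \leq 1/9$, the query complexity is $\Theta((\log n)/\eps)$.
\end{theorem}

The theorem also saves a logarithmic factor on the stripe, although the stripe tester of~\cite{BBB20} is one-sided and distribution-free and ours is neither. Our tester errs on a convex input only by exhausting its query budget. Without the budget it has one-sided error, and the bound holds in expectation on convex inputs. We leave open whether one-sided error is compatible with this bound in the worst case.

\subsection{Techniques} \label{ss:tech}

The idea that we take from~\cite{AFM17a,AFM17b} is the following. A coarse approximation of a convex body suffices to cover its boundary by ellipsoids shaped like Macbeath regions~\cite{Mac52}. After an affine change of coordinates, the part of the body near each ellipsoid is an instance of the original problem that needs less accuracy. The cover is small because Macbeath regions with overlapping centers have comparable shapes, as in the economic cap covering theorem~\cite{ELR70,BaL88}.

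We turn this recursion into a \emph{spot check}, in the style of Erg\"un et al.~\cite{EKKRV00} and of~\cite{PRR03,BBB20}. Each node of the hierarchy queries $O(1)$ points, called pivots, and the answers determine its children. A point passes the check if it is consistent with the pivots of the nodes that it visits. The difficulty is to show that all passing points agree with a \emph{single} convex object. We do not try to glue local approximations together. A passing point is consistent with all its pivots at once, so one hyperplane separates it from them. This hyperplane selects one path in the hierarchy, and any point that could contradict the hyperplane must visit that same path.

For sets, the total volume of the nodes decays geometrically with the level, so a random point visits $O(1)$ nodes. We build this hierarchy in Section~\ref{s:hier} and prove the upper bound of Theorem~\ref{thm:sets} in Section~\ref{s:sets}.

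On the grid there is no such decay. Losing a constant factor per level, as the recursion in~\cite{AFM17b} does, would cost a power of $n$. In addition, the relevant ellipsoids can be thin enough to fall between lattice hyperplanes. In Section~\ref{s:grid} we draw all nodes from one fixed family of ellipsoids, so that different paths merge. We count the nodes globally through Macbeath regions of the epigraph, and we handle thinness by treating each residue class modulo a constant separately. Each path minimizes a convex function over lattice points with $O(\log N)$ comparisons. That this is possible was shown by Veselov et al.~\cite{VGZC20}. What we need in addition is that the paths for \emph{all} linear perturbations of $f$ share their queries. Section~\ref{s:red} derives Theorem~\ref{thm:lp} and the lower bounds.

\section{Geometric Preliminaries} \label{s:prelim}

A \emph{convex body} is a compact convex set of dimension at least one. It may lie in a proper flat, and its interior and volume are taken in its affine hull. For a unit vector $u$, let $\width_u(A)$ be the length of the projection of $A$ onto $u$. If $A$ is centrally symmetric, $A^\lambda$ is its scaling by $\lambda$ about its center, and $\bar A = (A-A)/2$ is its translate centered at the origin. By John's theorem~\cite{Joh48}, every convex body $A$ contains an ellipsoid $J$, its \emph{John ellipsoid}, with $A \subseteq J^d$.

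We fix $\Lambda = (32d)^{d+1}$. The construction has one further parameter $0 < \delta \leq 2^{-d}$, a sufficiently small constant. The constants $c_1, c_2, c_3$ below depend on $d$ but not on $\delta$.

\begin{lemma} \label{lem:sym}
Let $A$ be a centrally symmetric convex body, and let $\lambda \geq 1$.
\begin{enumerate}
\item[$(a)$] If $A \subseteq A'$ and $A'$ is a centrally symmetric convex body, then $\bar A \subseteq \bar A'$ and $A^\lambda \subseteq (A')^\lambda$.
\item[$(b)$] If $z \in \aff(A) \setminus A^\lambda$, then $\vol(\conv(A \cup \{z\})) \geq \frac{\lambda}{2d} \vol(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $A^\lambda = A + (\lambda-1)\bar A$. For (b), let $s$ be the distance from $z$ to the center of $A$, and let $\pi$ be the volume of the projection of $A$ along the line through these two points. Chords of $A$ parallel to this line have length at most $2s/\lambda$, so $\vol(A) \leq 2s\pi/\lambda$. The convex hull has a parallel chord of length at least $s$, so by Steiner symmetrization its volume is at least $s\pi/d$.
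\end{proof}

\subsection{Caps and Macbeath Regions}

A \emph{cap} of a convex body $A$ is its intersection with a closed halfspace. The \emph{Macbeath region} of $w \in A$ is $M_A(w) = A \cap (2w - A)$, which is symmetric about $w$. The following standard observation says that a point deep inside a cap determines the shape of that cap.

\begin{lemma} \label{lem:mac}
Let $C$ be a cap of $A$, and let $E$ be an ellipsoid with $E \subseteq C \subseteq E^\lambda$. For every $w \in E^{1/2}$ we have $\frac12 \bar E \subseteq M_A(w) - w \subseteq 2\lambda \bar E$.
\end{lemma}

\begin{proof}
The set $w + \frac12 \bar E$ lies in $E \subseteq A$ and is symmetric about $w$, which gives the first inclusion. If $w \pm v \in A$, then one of these two points lies in $C$, because $w$ does. Hence $v \in C - C \subseteq 2\lambda \bar E$.
\end{proof}

\subsection{Canonical Ellipsoids and Nets}

We round every convex body to a member of a fixed family. This plays the role that a maximal packing of Macbeath regions plays in~\cite{AFM17a}, but it does not depend on the input.

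\begin{lemma} \label{lem:canon}
Every flat $H$ has a family of ellipsoids spanning $H$, called \emph{canonical}, such that the following hold for every convex body $A$ with $\aff(A) = H$.
\begin{enumerate}
\item[$(a)$] There is a canonical ellipsoid $E = E(A)$ with $E \subseteq A \subseteq E^{4d}$.
\item[$(b)$] The number of canonical ellipsoids $E \subseteq A$ with $\vol(E) \geq \vol(A)/\lambda$ is bounded in terms of $d$ and $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $E$ and $E'$ \emph{close} if $E \subseteq (E')^2$ and $E' \subseteq E^2$. Take a maximal family in which no two distinct members are close. Let $J$ be the John ellipsoid of $A$. Some member $E$ is close to $J^{1/2}$. Then $E \subseteq J \subseteq A$, and $A \subseteq J^d \subseteq E^{4d}$ by Lemma~\ref{lem:sym}(a).

Closeness is affinely invariant, so for (b) we may take $J$ to be the unit ball. The ellipsoids inside $J^d$ of volume at least $\vol(J)/\lambda$ form a compact set. Every ellipsoid has a neighborhood whose members are pairwise close. A bounded number of these neighborhoods cover the compact set, and each holds at most one canonical ellipsoid.
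\end{proof}

A finite set $P \subseteq K$ is a \emph{$\rho$-net} of a convex body $K$ if it meets every ball of radius $\rho$ contained in $K$. Balls are taken in $\aff(K)$.

\begin{lemma} \label{lem:net}
Let $P$ be a $\rho$-net of $K$, and let $0 < \theta < 1$. If a convex set $A \subseteq K$ contains the ball of radius $3\rho/\theta$ about $z$, then $\conv(P \cap \inter A) \supseteq z + (1-\theta)(A - z)$.
\end{lemma}

\begin{proof}
Let $v \in z + (1-\theta)(A-z)$. The ball of radius $3\rho$ about $v$ lies in $A$. For each unit vector $u$ parallel to $\aff(K)$, the ball of radius $\rho$ about $v + \frac32 \rho u$ lies in $\inter A$ and contains a point $p \in P$. This point has $u \cdot (p - v) > 0$. So no hyperplane separates $v$ from $P \cap \inter A$.
\end{proof}

\section{Hierarchy of Ellipsoids for an Arbitrary Set} \label{s:hier}

Let $S \subseteq \RE^d$ be any set. We call its points \emph{positive} and all other points \emph{negative}. A \emph{node} is a $d$-dimensional ellipsoid $E$, and its \emph{window} is $K = E^\Lambda$. Fix once and for all a $(\delta/12)$-net of the ball of radius $\Lambda$. The \emph{pivots} $P(E) \subseteq K$ are the image of this net under an affine map that takes the unit ball to $E$. Let $I = \conv(P(E) \cap S)$.

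If $I$ does not contain $E^{1/2}$, the node has no children. Otherwise, take the center of $E$ as the origin. For each unit vector $u$, let
\[
 s(u) = \max_{z \in I} u \cdot z, \qquad C_u = \{z \in I : u \cdot z \geq (1-\delta)\, s(u)\}.
\]
The \emph{child in direction $u$} is the canonical ellipsoid $E(C_u)$. Many directions give the same child, and we keep one copy of each. The children are thus determined by $O(1)$ queries. By Lemma~\ref{lem:net} with $\theta = 1/2$, a node has children whenever all its pivots inside $E$ are positive.

\begin{lemma} \label{lem:level}
Let $E$ be a node that has children. Write $E'$ for a child and $K'$ for its window.
\begin{enumerate}
\item[$(a)$] Every child satisfies $E' \subseteq I$ and $\bar K' \supseteq \frac{\delta}{16d} \bar K$.
\item[$(b)$] The volumes of the children's windows sum to at most $c_1 \delta\, \vol(K)$.
\item[$(c)$] If $E'$ is the child in direction $u$, then $\width_u(K') \leq \Lambda \delta \, \width_u(K)$.
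\item[$(d)$] Let $A$ be a convex set with $A \cap P(E) = S \cap P(E)$. Every $z \in A \cap K$ with $u \cdot z \geq s(u)$ lies in the window of the child in direction $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E' = E(C_u)$, so that $E' \subseteq C_u \subseteq (E')^{4d}$. Write $s = s(u)$, and let $a \in I$ satisfy $u \cdot a = s$.

We begin with (a). Every $z \in E^{1/2}$ has $-z \in I$, and so $u \cdot z \geq -s$. Hence $a + \frac{\delta}{2}(E^{1/2} - a) \subseteq C_u$. By Lemma~\ref{lem:sym}(a), $\frac{\delta}{4} \bar E \subseteq 4d \bar E'$, as required. Part (c) follows from $\width_u(E') \leq \width_u(C_u) \leq \delta s \leq \delta\, \width_u(K)$.

For (b), consider a point $w \in (E')^{1/2}$. Lemma~\ref{lem:mac} gives $\frac12 \bar E' \subseteq M_I(w) - w \subseteq 8d \bar E'$. Thus $E' \subseteq w + \frac32 \bar E'$ lies in the body $M_I(w)^3$, whose volume is at most $(24d)^d \vol(E')$. That body depends only on $w$. By Lemma~\ref{lem:canon}(b), the number of children with $w \in (E')^{1/2}$ is bounded in terms of $d$. All children lie in $I \setminus \inter((1-\delta) I)$, a set of volume at most $d \delta \, \vol(K)$. Since $\vol(K') = (2\Lambda)^d \vol((E')^{1/2})$, part (b) follows.

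For (d), note that $A \cap K \supseteq I \supseteq E^{1/2}$. Apply Lemma~\ref{lem:net} to $A \cap K$ with $\theta = \delta/(1+\delta) \geq \delta/2$, in coordinates where $E$ is the unit ball. It shows that $z' = z/(1+\delta)$ lies in $I$. As $u \cdot z' \geq (1-\delta)s$, we have $z' \in C_u$. The points $a$ and $(1-\delta)a$ also lie in $C_u$. Therefore
\[
 z ~=~ z' + \delta a + \delta(z' - a) ~\in~ C_u + 2(C_u - C_u) ~\subseteq~ (E')^{20d} ~\subseteq~ K'. \qedhere
\]
\end{proof}

By (a) and (b), a node has $O(1)$ children. Starting from a root $E_0$ at level $0$, we obtain a tree, which may be infinite. Nothing in its definition or in Lemma~\ref{lem:level} assumes that $S$ is convex.

\section{Testing Convex Sets} \label{s:sets}

We first describe the spot check. It assumes that we are given an ellipsoid $E_0$ such that $S \subseteq K_0 = E_0^\Lambda$, and a set $Y$ of $O(1)$ positive points with $E_0 \subseteq \conv(Y)$. Choose coordinates in which $K_0$ is the unit ball, and let $\eta_i = 2(\Lambda\delta)^i$. The check of a point $z \in K_0$ runs as follows.

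\begin{enumerate}
\item Query $z$, the points of $Y$, and the pivots of the root.
\item Descend the tree. A node at level $i \geq 1$ is \emph{visited} if its parent is visited and its window is within distance $\eta_i$ of $z$. Query the pivots of every visited node.
\item The point $z$ \emph{fails} if some queried negative point lies in the convex hull of the queried positive points. It \emph{passes} if the descent ends without this happening.
\end{enumerate}

If $S$ is convex, no point fails. The next two lemmas hold for every $S$.

\begin{lemma} \label{lem:cost}
For a uniformly random $z \in K_0$, the check makes $O(1)$ queries in expectation. In particular, almost every point either passes or fails.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:level}(a), a window $K$ at level $i$ contains the ball of radius $(\delta/16d)^i$ about its center. So the points within distance $\eta_i$ of $K$ lie in $K^\lambda$, where $\lambda = 3(16d\Lambda)^i$. By Lemma~\ref{lem:level}(b), the windows at level $i$ have total volume at most $(c_1\delta)^i \vol(K_0)$. The expected number of visited nodes at level $i$ is therefore at most $3^d \big((16d\Lambda)^d c_1 \delta\big)^i$. For small enough $\delta$ this is at most $3^d 2^{-i}$.
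\end{proof}

\begin{lemma} \label{lem:sound}
There is a convex set $A$ with $Y \subseteq A \subseteq \conv(S)$ that contains every passing positive point and no passing negative point.
\end{lemma}

\begin{proof}
Let $A$ be the convex hull of $Y$ and the passing positive points. Let $x$ be a passing negative point, and let $J$ be the convex hull of the positive points queried in its check. Then $x \notin J$. Let $\hat x$ be the point of $J$ nearest to $x$, and let $u$ be the unit vector pointing from $\hat x$ to $x$. Thus $u \cdot z \leq u \cdot \hat x$ for all $z \in J$. Let $Z$ consist of $\hat x$ and all passing positive points $y$ with $u \cdot y \geq u \cdot \hat x$.

Starting from the root, let $E_{i+1}$ be the child of $E_i$ in direction $u$, and let $K_i$ be the window of $E_i$. We claim that if $x$ visits $E_0, \ldots, E_{i-1}$, then $E_i$ exists and
\[
 E_i \subseteq J, \qquad \width_u(K_i) \leq \eta_i, \qquad Z \subseteq K_i .
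\]
For $i = 0$ this holds because $Y \subseteq J \subseteq \conv(S) \subseteq K_0$. Assume it up to $i$, and suppose that $x$ visits $E_i$. Since $x$ passes, $J \cap P(E_i) = S \cap P(E_i)$. The pivots inside $E_i \subseteq J$ are therefore positive, and $E_i$ has children. The hull $I$ of its positive pivots lies in $J$. By Lemma~\ref{lem:level}(a) and~(c), $E_{i+1} \subseteq J$ and $\width_u(K_{i+1}) \leq \eta_{i+1}$.

In direction $u$, every point of $Z$ is at least as high as every point of $I$. Applying Lemma~\ref{lem:level}(d) to the convex set $J$ gives $\hat x \in K_{i+1}$. Any other $y \in Z$ lies in $K_0, \ldots, K_i$, so it visits $E_i$. Since $y$ passes, the hull of the positive points queried in its own check contains $y$ and agrees with $S$ on $P(E_i)$. Applying Lemma~\ref{lem:level}(d) to that hull gives $y \in K_{i+1}$. This proves the claim.

The point $x$ visits finitely many nodes. Let $E_i$ be the first node of the path that it does not visit. As $\hat x \in K_i$, we have $\|x - \hat x\| > \eta_i$. Every $y \in Z$ then satisfies $u \cdot y \leq u \cdot \hat x + \eta_i < u \cdot x$. The remaining passing positive points, and the points of $Y$, satisfy $u \cdot y \leq u \cdot \hat x < u \cdot x$. Hence $x \notin A$.
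\end{proof}

The \emph{sampling test} with parameter $\beta$ checks $\lceil 3/\beta \rceil$ independent uniform points of $K_0$ and rejects if one of them fails. It stops and accepts if the number of queries exceeds ten times the bound on its expectation from Lemma~\ref{lem:cost}. This test makes $O(1/\beta)$ queries and never rejects a convex set. If the failing points fill at least a $\beta$ fraction of $K_0$, it rejects with probability at least $1 - e^{-3} - 0.1 > 0.85$.

It remains to find the root. For this we use a standard exchange argument (see~\cite{GaW01}).

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:sets}]
Query $k = \lceil 40(d+1)/\eps \rceil$ uniform points of the cube. If the positive ones do not affinely span $\RE^d$, accept. Otherwise, let $Y$ be the vertex set of a largest simplex that they span, let $E_0$ be its John ellipsoid, and let $K_0 = E_0^\Lambda$. Run the sampling test on $S \cap K_0$ with $\beta = \eps/(2\Lambda^d)$, treating points outside the cube as negative. This takes $O(1/\eps)$ queries. If $S$ is convex then so is $S \cap K_0$, and we accept.

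Let $S$ be $\eps$-far from convex. Then $\vol(S) \geq \eps$. By Chebyshev's inequality, the sample has at least $d+1$ positive points with probability at least $0.95$, and these almost surely span $\RE^d$.

A point whose barycentric coordinates with respect to $Y$ all lie in $[-1,1]$ belongs to $E_0^{d(d+1)} \subseteq K_0$. So any $z \notin K_0$ can replace a point of $Y$ to give a strictly larger simplex. Now draw one more uniform point $z$. If $Y$ is defined and $z \in S \setminus K_0$, then $z$ is a vertex of every largest positive simplex of the enlarged sample. At most $d+1$ of the $k+1$ points have this property, so by symmetry the event has probability at most $(d+1)/(k+1)$. By Markov's inequality, the probability that $Y$ is defined and $\vol(S \setminus K_0) > \eps/2$ is at most $0.05$.

Thus, with probability at least $0.9$, the set $S \cap K_0$ is $(\eps/2)$-far from convex. By Lemmas~\ref{lem:cost} and~\ref{lem:sound}, the failing points then have volume at least $\eps/2$. Since $\vol(K_0) \leq \Lambda^d$, they fill at least a $\beta$ fraction of $K_0$. Overall, we reject with probability at least $3/4$.
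\end{proof}

\section{Testing Functions on a Grid} \label{s:grid}

This section proves the upper bound of Theorem~\ref{thm:grid}. Let $B = \conv(X)$, and write $\#A = |A \cap \ZZ^d|$. Let $q$ be an integer that is large in terms of $d$ and $\delta$. The \emph{classes} are the nonempty sets $X_a = X \cap (a + q\ZZ^d)$. There are at most $q^d = O(1)$ of them.

\subsection{Thick Regions}

For a compact convex set $K$, let $L(K)$ be the linear span of $(K - K) \cap q\ZZ^d$. We call $K$ \emph{thick} if it contains an integer point and $L(K)$ is the span of $K - K$.

Suppose that $K$ contains a point $v \in X_a$. A \emph{reduction step} replaces $K$ by $K \cap (v + L(K))$. It removes no point of $X_a$ and does not depend on the choice of $v$. If it changes $K$, it lowers the dimension. Repeating it until nothing changes gives a thick set, the \emph{reduction} of $K$.

In the affine hull of a thick body we normalize volume so that the integer points have density one. Let $\delta_0 = \delta/(16d)^d$.

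\begin{lemma} \label{lem:thick}
Every thick convex body $K$ has a set $P(K) \subseteq K \cap \ZZ^d$ of $O(1)$ \emph{pivots} with the following properties. Let $A \subseteq K$ be a convex body spanning $\aff(K)$ with $\vol(A) \geq \delta_0 \vol(K)$.
\begin{enumerate}
\item[$(a)$] The set $\conv(P(K) \cap \inter A)$ contains a translate of $\frac12 A$.
\item[$(b)$] Every convex body $A'$ with $A \subseteq A' \subseteq \aff(K)$ satisfies $\frac12 \vol(A') \leq \#A' \leq 2 \vol(A')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Measure lengths in $\aff(K)$ so that the John ellipsoid of $K$ is a unit ball. The John ellipsoid of $A$ has bounded axes and volume bounded below. Hence $A$ contains a ball of radius $r$ about some point $z$, where $r > 0$ depends only on $d$ and $\delta$.

By thickness, $(K-K)/q$ contains $\dim K$ linearly independent integer vectors, each of length at most $2d/q$. Integer translates of the half-open parallelepiped that they span tile $\aff(K)$. Each tile contains as many integer points as its volume, and has diameter at most $\rho = 2d^2/q$. Choose $q$ so that $\rho \leq r/(24d)$.

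The tiles that meet $A'$ lie in $z + (1 + \rho/r)(A' - z)$. The tiles that meet $z + (1 - \rho/r)(A' - z)$ lie in $A'$. This proves (b).

Let $P(K)$ be a maximal $(r/12)$-separated set of integer points of $K$. It has size $O(1)$. Every point of $\aff(K)$ is within $r/24$ of an integer point, so $P(K)$ is an $(r/6)$-net of $K$. Now (a) is Lemma~\ref{lem:net} with $\theta = 1/2$.
\end{proof}

We fix one such set $P(K)$ for each $K$. If $K$ is a single integer point, we put $P(K) = K$.

\subsection{Searching for a Minimum}

The procedure $\Search(h,a)$ takes any function $h \colon X \to \RE$ and a class $X_a$. It maintains a convex set $K \subseteq B$ and a threshold $\tau$, initially $K = B$ and $\tau = \infty$. It repeats the following \emph{round}.

\begin{enumerate}
\item If $K \cap X_a = \emptyset$, halt. Otherwise replace $K$ by its reduction, which we call the \emph{region} of the round, and query $P(K)$. If $K$ is a point, halt.
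\item Let the \emph{level} $t$ be the least pivot value for which $T = \conv\{p \in P(K) : h(p) \leq t\}$ spans $\aff(K)$ and has $\vol(T) \geq \delta\, \vol(K)$. If no pivot in $P(K)$ has value less than $t$, or if $\vol(T) > 2^d \delta \, \vol(K)$, halt.
\item Let $E = E(T)$. If $t < \tau$, the round is a \emph{record}, and we set $\tau \gets t$ and $K \gets E^\Lambda \cap B$. Otherwise we set $K \gets E^\Lambda \cap K$.
\end{enumerate}

The level exists by Lemma~\ref{lem:thick}(a), since $\delta \leq 2^{-d}$. The procedure uses $h$ only by comparing its values at queried points. Step~3 does not change $\aff(K)$, and in that step the region $K$ satisfies
\begin{equation} \label{eq:vol}
 (4d)^{-d} \delta \, \vol(K) ~\leq~ \vol(E) ~\leq~ 2^d \delta \, \vol(K).
\end{equation}
In particular, Lemma~\ref{lem:thick} applies to any translate of $\frac14 \bar E$ inside $K$. A record discards the earlier constraints on $K$, which is what allows different searches to merge.

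\begin{lemma} \label{lem:search}
In Step~3, $\#E^\Lambda \leq c_2 \delta \, \#K$, where $K$ is the region. Consequently, the search makes $O(\log N)$ queries. If $h$ is the restriction of a convex function on $\RE^d$, also denoted by $h$, then the following hold.
\begin{enumerate}
\item[$(a)$] If in Step~2 some $z \in K$ has $h(z) < t$, then the search does not halt in that step, and $z \in E^\Lambda$.
\item[$(b)$] At all times, $K$ contains every $z \in B$ with $h(z) < \tau$ that lies in $X_a$ or in $\aff(K)$.
\item[$(c)$] Some queried point has value at most $\min_{X_a} h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:thick}(b) and~\eqref{eq:vol} give the first claim with $c_2 = 4(2\Lambda)^d$. We take $\delta \leq 1/(2c_2)$, so that $\#K$ is at least halved in every round.

For (a), let $A = \conv(T \cup \{z\})$. We have $h \leq t$ on $A$ and $h(z) < t$, so $h < t$ on $\inter A$. By Lemma~\ref{lem:thick}(a), the pivots in $\inter A$ span a volume of at least $2^{-d} \vol(A)$. By the minimality of $t$, this volume is less than $\delta \, \vol(K)$. Hence some pivot has value less than $t$, and $\vol(T) \leq \vol(A) < 2^d \delta\, \vol(K)$. So the search does not halt. Moreover, $\vol(A) < 2^d \vol(T) \leq (8d)^d \vol(E)$, and Lemma~\ref{lem:sym}(b) gives $z \in E^\Lambda$.

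Statement (b) holds initially. A reduction step preserves it, because it intersects $K$ with a flat containing $K \cap X_a$. Step~3 preserves it by (a), because the new threshold is at most $t$ and at most the old threshold.

For (c), let $z$ minimize $h$ over $X_a$, and consider the moment of halting. If $h(z) \geq \tau$, we are done, as $\tau$ is then the value of a pivot. Otherwise $z \in K$ by (b). Then either $K = \{z\}$ and $z$ was queried, or the search halted in Step~2 and $h(z) \geq t$ by (a).
\end{proof}

\subsection{Counting the Regions}

For a \emph{slope} $g \in \RE^d$, let $f_g(x) = f(x) - g \cdot x$. Let $y \in X_a$. A round of $\Search(f_g,a)$ is \emph{visible} to $y$ if no pivot $p$ of an earlier round has $f_g(p) < f_g(y)$. Let $V(y) \subseteq X$ be the set of pivots of all rounds visible to $y$, over all slopes $g$.

The set $V(y)$ can be found by querying only $y$ and its own elements. Indeed, once the pivots of the visible rounds numbered at most $i$ have been queried, we know for every $g$ whether round $i+1$ is visible and what its pivots are.

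Our goal is to show that $|V(y)| = O(\log N)$ on average when $f$ is convex. In the rest of this subsection, $f$ is a convex function on $\RE^d$ and the class $X_a$ is fixed. A \emph{record ellipsoid} is an ellipsoid chosen in a record round of $\Search(f_g,a)$ for some $g$. The first lemma is the lattice counterpart of Lemma~\ref{lem:level}(b).

\begin{lemma} \label{lem:records}
Every $w \in X$ lies in $E^{1/2}$ for only $O(\log N)$ record ellipsoids $E$.
\end{lemma}

\begin{proof}
For each such $E$, fix a search and a record round that produce it. Let $h = f_g$ be the function searched, $t$ the level, and $F$ the linear span of $\bar E$. Define
\[
 D = \{v \in \RE^d : w \pm v \in B,~ h(w+v) + h(w-v) < 2t\}, \qquad \hat D = \conv(D \cap \ZZ^d).
\]
Both sets are convex and symmetric about the origin, and $\hat D \subseteq D$. Up to its boundary, $w + D$ is the projection of a Macbeath region of the epigraph of $f$ over $B$. The slope affects $h(w+v) + h(w-v)$ only by an additive constant. So the sets $D$ belonging to different ellipsoids are sublevel sets of the one function $v \mapsto f(w+v) + f(w-v)$, and they are nested. We claim that
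\begin{enumerate}
\item[(i)] $\frac18 \bar E \subseteq \hat D \cap F \subseteq 2\Lambda \bar E$, and $F$ is spanned by integer points of $\hat D$;
\item[(ii)] $D \cap q\ZZ^d \subseteq F$.
\end{enumerate}

Since the round did not halt, some pivot in $T$ has value less than $t$, and so $h < t$ on $\inter T$. The ellipsoid $w + \frac14 \bar E$ lies in $\inter T$, which shows that $h(w) < t$ and $\frac14 \bar E \subseteq D$. By Lemma~\ref{lem:thick}(a), the hull of the pivots in $w + \frac14 \bar E$ contains a translate of $\frac18 \bar E$. Subtracting $w$, we see that integer points of $\hat D$ span $F$, and that $\hat D \cap F$ contains a translate of $\frac18 \bar E$. By symmetry it contains $\frac18 \bar E$ itself.

Now let $v \in D$. After changing the sign of $v$ if necessary, the point $z = w + v \in B$ has $h(z) < t$. As the round is a record, $t < \tau$ at all times before its Step~3. If $v \in F$, then $z$ lies in the region by Lemma~\ref{lem:search}(b), and in $E^\Lambda$ by Lemma~\ref{lem:search}(a). Hence $v \in 2\Lambda \bar E$, which completes (i).

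Suppose instead that $v \in q\ZZ^d$. The flat $\aff(K)$ only shrinks during the search, so up to this round it always contains $w$. By Lemma~\ref{lem:search}(b), $w \in K$ throughout. We show that $z \in K$ throughout as well. This is true initially. Step~3 keeps $\aff(K)$, so it keeps $z$ by Lemma~\ref{lem:search}(b). Before a reduction step we have $w, z \in K$, so $v \in L(K)$. The step keeps $w$, and therefore keeps $w + v$. Thus $w$ and $z$ both lie in the region of the round, and $v \in F$. This proves (ii).

Group the ellipsoids by the dimension of $\hat D$ and by $\lfloor \log_2 \vol(\hat D) \rfloor$, where the volume is now Euclidean. Each $\hat D$ is a lattice polytope in $[-N,N]^d$, so its volume lies between $1/d!$ and $N^{O(1)}$. There are therefore $O(\log N)$ groups, and it suffices to show that each has $O(1)$ members.

Let $D_-$ and $D_+$ be the smallest and largest of the nested sets $\hat D$ in one group. By Lemma~\ref{lem:sym}(b), $D_+ \subseteq 4d D_-$. Let $F_0$ be the span of $D_- \cap q\ZZ^d$. By (ii), $F_0 \subseteq F$ for every member of the group. Cover $D_+$ by $O(1)$ translates of $\frac{1}{2q} D_-$. If two integer points lie in the same translate, then $q$ times their difference lies in $D_- \cap q\ZZ^d$. So the integer points of $D_+$ lie in $O(1)$ cosets of $F_0$. By (i), $F$ is spanned by $F_0$ and some of these cosets, which leaves $O(1)$ possibilities for $F$.

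Finally, fix $F$. By (i), every member $E$ with this $F$ satisfies
\[
 E ~\subseteq~ w + \tfrac32 \bar E ~\subseteq~ w + 12 (D_+ \cap F), \qquad D_+ \cap F ~\subseteq~ 4d(\hat D \cap F) ~\subseteq~ 8d\Lambda \bar E .
\]
These are canonical ellipsoids of the flat $w + F$ that fill a constant fraction of one convex body. By Lemma~\ref{lem:canon}(b), there are $O(1)$ of them.
\end{proof}

Rounds that are not records need a different argument, because their ellipsoids are shaped partly by the boundary of the current region. We show that such rounds hardly branch.

\begin{lemma} \label{lem:count}
If $f$ is convex, then $\sum_{y \in X_a} |V(y)| = O(N \log N)$.
\end{lemma}

\begin{proof}
Consider a round of $\Search(f_g,a)$ that is visible to $y$. Put $h = f_g - f_g(y)$, which does not change the course of the search. All earlier pivots have $h \geq 0$. The level of each earlier round exceeds the value of one of its pivots, so $\tau > 0 = h(y)$. By Lemma~\ref{lem:search}(b), $y$ lies in the region. Let $\KK$ be the set of distinct regions of rounds visible to some $y \in X_a$. A region determines its $O(1)$ pivots, so it suffices to show that $\sum_{K \in \KK} \#K = O(N \log N)$.

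The first region is the same for all slopes, and it contributes at most $N$. The first round either halts or is a record. So every other visible round follows a record, with some ellipsoid $E$, and then $i \geq 0$ rounds that are not records. Let $\KK_i(E)$ be the set of regions obtained in this way. They all lie in $E^\Lambda$, and $\KK_0(E)$ has at most one element. Each element of $\KK_{i+1}(E)$ is the reduction of $(E')^\Lambda \cap K$, where $K \in \KK_i(E)$ is the region of the preceding round and $E'$ is the ellipsoid chosen in that round. We claim that, for fixed $E$ and $K$, at most $c_3$ ellipsoids $E'$ occur.

Let $o$ be the center of $E$. Fix an affine function $\ell \leq f$ with $\ell(o) = f(o)$, and let $h_E = f - \ell \geq 0$. This function does not depend on the slope. Take an occurrence of $E'$, with $y$ and $h$ as above. All pivots up to and including those of $K$ have $h \geq 0$. Let $\tau$ be the level of the record and $t$ the level of the round at $K$. Then $0 < \tau \leq t$ and $y \in K$.

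We first compare $h$ with $h_E$. On $E$ we have $h \leq \tau$. By Lemma~\ref{lem:thick}(a), the record round has a pivot $p \in E^{1/2}$. It is the midpoint of $o$ and a point of $E$, so $0 \leq h(p) \leq (h(o) + \tau)/2$. Hence $|h(o)| \leq \tau$. The affine function $\psi = h - h_E$ satisfies $\psi \leq \tau$ on $E$ and $\psi(o) = h(o)$. By the symmetry of $E$, it follows that $|\psi - \psi(o)| \leq 2\tau$ on $E$. Therefore
\[
 |h - h_E| ~\leq~ (2\Lambda + 1)\tau ~\leq~ 3\Lambda t \qquad \text{on } E^\Lambda \supseteq K .
\]

Let $U = \{z \in K : h_E(z) \leq 4\Lambda t\}$. Since $h \leq t$ on $E'$, we have $E' \subseteq U$. On $U$ we have $h \leq 7\Lambda t$. Shrink $U$ towards $y$ by the factor $8\Lambda$. As $h(y) = 0$, the result is a subset of $K$ on which $h < t$, and by Lemma~\ref{lem:search}(a) it lies in $(E')^\Lambda$. With~\eqref{eq:vol} we obtain $\vol(U) \leq (16\Lambda^2)^d \delta\, \vol(K)$.

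There are finitely many possible $E'$, each being determined by a subset of $P(K)$. Choose one occurrence of each. The resulting sets $U$ are sublevel sets of $h_E$ on $K$, so the largest of them contains every $E'$. By~\eqref{eq:vol}, each $E'$ fills at least a $(64 d \Lambda^2)^{-d}$ fraction of this set. The fraction does not depend on $\delta$, so Lemma~\ref{lem:canon}(b) proves the claim.

Take $\delta \leq 1/(2c_2c_3)$. By the claim and Lemma~\ref{lem:search}, the sum of $\#K$ over $\KK_{i+1}(E)$ is at most half of the sum over $\KK_i(E)$. Hence, using Lemma~\ref{lem:thick}(b),
\[
 \sum_{i \geq 0} \sum_{K \in \KK_i(E)} \#K ~\leq~ 2\, \#E^\Lambda ~\leq~ 8(2\Lambda)^d \, \#E^{1/2}.
\]
The integer points of $E^{1/2}$ belong to $X$. By Lemma~\ref{lem:records}, the sum of $\#E^{1/2}$ over all record ellipsoids is $O(N \log N)$.
\end{proof}

\subsection{The Spot Check}

We return to an arbitrary function $f \colon X \to \RE$. The check of a point $y$ looks for a subgradient at $y$ by adding violated constraints one at a time, in the manner of Clarkson~\cite{Cla94}.

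\begin{enumerate}
\item Query $Q = V(y) \cup \{y\}$. If the restriction of $f$ to $Q$ is not convex, $y$ \emph{fails}.
\item Choose, by a fixed rule, a slope $g$ with $f_g(p) \geq f_g(y)$ for all $p \in Q$. If there is none, $y$ \emph{fails}.
\item Run $\Search(f_g,b)$ for every class $X_b$, breaking ties between equal values by the lexicographic order of the points. Let $m$ be the lowest point queried by these searches, with ties broken in the same way. If $f_g(m) \geq f_g(y)$, then $y$ \emph{passes} with slope $g$. Otherwise add $m$ to $Q$ and return to Step~2.
\end{enumerate}

Every repetition adds a new point to $Q$, so the check terminates. The searches in Step~3 coincide with $\Search(f_{g'},b)$ for a slightly perturbed slope $g' = g - \eta\xi$. Here $\xi \cdot x$ is strictly increasing in the lexicographic order on $X$, and $\eta > 0$ is small enough to preserve all strict inequalities between values of $f_g$ on $X$.

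\begin{lemma} \label{lem:gridsound}
The restriction of $f$ to the passing points is convex.
\end{lemma}

\begin{proof}
Let $x$ pass with slope $g$, and let $y \in X_b$ pass. Suppose that $f_g(y) < f_g(x)$. Since $x$ passes, every pivot $p$ of $\Search(f_{g'},b)$ has $f_g(p) \geq f_g(x)$, and hence $f_{g'}(p) > f_{g'}(y)$. So every round of this search is visible to $y$, and all its pivots lie in $V(y)$. Since $y$ passes, some convex function $\tilde f$ on $\RE^d$ agrees with $f$ on $V(y) \cup \{y\}$. The search runs identically on $\tilde f_{g'}$. By Lemma~\ref{lem:search}(c), it has a pivot $p$ with $f_{g'}(p) \leq f_{g'}(y)$, which is a contradiction.

Thus $f(y) \geq f(x) + g \cdot (y - x)$ for all passing $y$. The maximum of these affine functions over all passing $x$ is convex, and it agrees with $f$ at every passing point.
\end{proof}

\begin{lemma} \label{lem:gridcost}
If $f$ is convex, every point passes, and the checks of all $N$ points make $O(N \log N)$ queries in total.
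\end{lemma}

\begin{proof}
Step~1 does not fail, and a subgradient at $y$ is always available in Step~2. So every point passes. Lemma~\ref{lem:count}, summed over the classes, bounds the cost of Step~1. Each execution of Step~3 costs $O(\log N)$ queries. It remains to show that there are $O(N)$ pairs $(y,m)$ such that the check of $y$ adds $m$ to $Q$.

Consider such a pair, with $y \in X_a$ and slope $g$. Since $V(y) \subseteq Q$, induction on the rounds shows that every round of $\Search(f_g,a)$ is visible to $y$ and has no pivot lower than $y$. By Lemma~\ref{lem:search}(c), $y$ minimizes $f_g$ over $X_a$. By the same lemma applied to $f_{g'}$, the point $m$ is the lexicographically first minimizer of $f_g$ over $X$.

Let $(y^*,m^*)$ be another such pair, with slope $g^*$, and suppose that $y^* \in X_a$ and $y^* + m^* = y + m$. Adding $f_g(y) \leq f_g(y^*)$ and $f_g(m) \leq f_g(m^*)$ gives $f(y) + f(m) \leq f(y^*) + f(m^*)$. The slope $g^*$ gives the reverse inequality, so equality holds throughout. Then $m$ and $m^*$ both minimize $f_g$, and both minimize $f_{g^*}$. Each is lexicographically no later than the other, so $m = m^*$ and $y = y^*$. A pair is therefore determined by the class of $y$ and the sum $y + m$. The number of pairs is at most $q^d\, |X + X| \leq (2q)^d N$.
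\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:grid}]
By Lemma~\ref{lem:gridcost}, there is a constant $c$ such that, for convex $f$, the check of a uniform point of $X$ makes at most $c \log N$ queries in expectation. Check $k = \lceil 2/\eps \rceil$ independent uniform points. Reject if one of them fails, or as soon as more than $3kc\log N$ queries are needed. Otherwise accept.

By Markov's inequality, a convex function is rejected with probability at most $1/3$. If $f$ is $\eps$-far from convex, then at least $\eps N$ points fail by Lemma~\ref{lem:gridsound}. We miss all of them with probability at most $e^{-2} < 1/3$.
\end{proof}

\section{Reductions and Lower Bounds} \label{s:red}

The tester for bounded functions applies the check of Section~\ref{s:sets} to the epigraph. The set $Y$ forces the repaired function to have the correct range.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:lp}]
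We work in dimension $d+1$. Let $S = \{(x,z) \in [0,1]^d \times [0,2] : z \geq f(x)\}$. A membership query costs at most one evaluation of $f$, and $S$ is convex if $f$ is. Let $Y \subseteq S$ be the vertex set of the cube $[0,1]^d \times [1,2]$, and let $E_0$ be the inscribed ball of this cube. Then $S \subseteq K_0 = E_0^\Lambda$. Run the sampling test with $\beta = \eps^p/\vol(K_0)$.

Let $A$ be the convex set of Lemma~\ref{lem:sound}. It contains $[0,1]^d \times [1,2]$ and lies in $[0,1]^d \times [0,2]$. Hence $\varphi(x) = \inf\{z : (x,z) \in A\}$ is a convex function from $[0,1]^d$ to $[0,1]$, and
\[
 \|f - \varphi\|_p^p ~\leq~ \|f - \varphi\|_1 ~=~ \vol(S \,\triangle\, A).
\]
The right side is at most the volume of the failing points. If $f$ is $\eps$-far from convex, these points therefore fill at least a $\beta$ fraction of $K_0$, and the test rejects with probability at least $0.85$.
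\end{proof}

The lower bounds in Theorems~\ref{thm:sets} and~\ref{thm:lp} come from hiding a small defect. For small $\gamma > 0$, choose $R$ uniformly from $\Omega(1/\gamma)$ disjoint cubes of volume $\gamma$ inside $[\frac14,\frac34]^d$. Any halfspace that contains a point of $R$ covers volume at least $4^{-d}$ of the unit cube.

A convex set either contains $R$ or is disjoint from the interior of such a halfspace. So $[0,1]^d \setminus R$ is $\eps$-far from convex when $\gamma = \eps$ is small. Likewise, a convex function is either less than $1/2$ on all of $R$, or at least $1/2$ on the part of the cube in such a halfspace. So the indicator function of $R$ is $\eps$-far from convex in $L_p$ when $\gamma = (2\eps)^p$ is small. To distinguish these inputs from the full cube and from the zero function, a tester must query a point of $R$ with constant probability. This takes $\Omega(1/\gamma)$ queries.

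For the grid we use the following result~\cite[Theorem~1.3]{BBB20}: for $1/n \leq \eps \leq 1/9$, every $\eps$-tester for convexity of functions $\varphi \colon [n] \to \RE$, adaptive or not, makes $\Omega(\log(\eps n)/\eps)$ queries. Given $\varphi$, define $f(x) = \varphi(x_1)$ on $[n]^d$. If $\varphi$ is convex, so is $f$. If $\varphi$ is $\eps$-far from convex, then a convex function differs from $f$ in at least $\eps n$ points of every line parallel to the first axis, so $f$ is $\eps$-far from convex. The lower bound therefore holds on $[n]^d$. For $\eps \geq n^{-0.99}$ it is $\Omega((\log n)/\eps)$, which completes the proof of Theorem~\ref{thm:grid}.

\end{document}
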